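\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bO}{\mathcal{O}}
\newcommand{\Dt}{\mathcal{D}}
\newcommand{\Lf}{\mathcal{L}}
\newcommand{\Ef}{\mathcal{E}}
\newcommand{\Af}{\mathcal{A}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\begin{document}

\title[Convergence rates for the Abelian sandpile]{On the rate of convergence of the Abelian sandpile to its scaling limit}
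\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the error in the scaling limit of the Abelian sandpile on $\Z^d$, $d\geq2$. The limit was constructed by Pegden and Smart for a single source and by Bou-Rabee for random initial data, using compactness arguments that give no rate. We treat the sandpile as a monotone finite difference scheme and compare its solutions on different lattices, using barrier functions whose curvature is concentrated on small caps. For lattice spacing $h$, we prove that the rescaled odometer converges with error $O(h^\alpha)$ for every $\alpha<1/(3d+5)$. No regularity of the limit is assumed. The result covers the single-source sandpile, the identity of the sandpile group, and bounded i.i.d.\ initial data, where it holds outside an event of stretched exponentially small probability. From this bound we deduce rates for local averages of the sandpile and for the shape of the toppled set.
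\end{abstract}

\maketitle

In this article, we prove that the Abelian sandpile converges to its scaling limit at an algebraic rate, in every dimension and for both deterministic and random initial data. In this model~\cite{BTW,Dhar}, a site of $\Z^d$ holding at least $2d$ grains topples by passing one grain to each neighbor. The \emph{odometer} records how many times each site topples before the configuration becomes stable.

Pegden and Smart~\cite{PS13} proved that when $n$ grains start at the origin, the rescaled odometer converges to the solution of an obstacle problem for a fully nonlinear elliptic operator. Bou-Rabee~\cite{BouRabee} proved the analogous result for stationary ergodic initial data. Like the Barles--Souganidis theorem for monotone schemes~\cite{BS}, both proofs extract subsequential limits and show that these coincide. They do not say how large a sandpile must be before it resembles its limit.

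The closest quantitative result is again due to Pegden and Smart~\cite{PS20}. They obtained a rate in the plane when the limit has additional regularity, and applied it to a boundary value problem on the square whose limit is explicit and piecewise quadratic. To our knowledge, no rate has been proved for the original single-source problem in any dimension $d\geq2$, or for the random problem of~\cite{BouRabee}. The standard error estimates for monotone schemes assume that the operator is convex~\cite{BJ,Krylov00} or uniformly elliptic~\cite{CS,Krylov14}. The quantitative homogenization theory of~\cite{AS} also assumes uniform ellipticity. The sandpile operator has neither property: in the plane it is described by an Apollonian circle packing~\cite{LPS}. For random data it is defined only implicitly.

Our starting point is an idea of Hamfeldt and Turnquist~\cite{HT}, who studied monotone schemes for linear equations on manifolds without boundary. They surround the point where the scheme cannot be trusted by a cap of radius $h^\gamma$. They then obtain a barrier by solving an auxiliary PDE whose right-hand side is large on the cap. The size of this barrier is controlled by an $L^d$ norm, and is therefore small. A discrete comparison principle turns it into an error bound, and derivatives are recovered afterwards with wide stencils.

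We take the auxiliary PDE to be a Monge--Amp\`ere equation, so that the barrier is convex, and we use it twice. In physical space, the cap surrounds the point source and the discontinuities of the data. In the space of positions and slopes, the cap is a thin neighborhood of the graph of a partial derivative of the solution. This second barrier takes the place of a regularity theory for the limit. Randomness is handled by a counting estimate: a macroscopic change in the odometer requires changing the initial data at many sites. Together these give an error bound $\bO(h^\alpha)$ for every $\alpha<1/(3d+5)$ (Theorem~\ref{thm:main}). The proof never identifies the limiting operator, and it does not assume that the limit exists.

In Section~\ref{sec:background}, we describe the sandpile as a monotone scheme and list the classical estimates we need. In Section~\ref{sec:sensitivity}, we examine how the odometer responds to changes in the data, beginning with an explicit example. In Section~\ref{sec:convergence}, we state and prove the main error bound. In Section~\ref{sec:density}, we use it to approximate the limiting density of sand. In Section~\ref{sec:examples}, we specialize to three standard sandpiles.

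\section{Background}\label{sec:background}

Throughout, $d\geq2$. We write $B_t(x)$ for the open ball, $\avg_B$ for the average over $B$, and $|X|$ for the operator norm of a matrix. For $p\in\R^d$ and a symmetric matrix $X$, we set
\[ P_{p,X}(\xi)=p\cdot\xi+\tfrac12X\xi\cdot\xi. \]
Unnumbered positive constants $c,C$ may change from line to line.

\subsection{The Abelian sandpile}
For a function $f$ on $h\Z^d$, we let
\[ \nabla_if(x)=\frac{f(x+he_i)-f(x)}{h},\qquad \Delta^hf(x)=\frac1{h^2}\sum_{|y-x|=h}(f(y)-f(x)). \]
Let $\Lambda\subset\Z^d$ be finite, and let $\partial\Lambda$ be the set of sites outside $\Lambda$ that have a neighbor in $\Lambda$. We write $\deg_A(x)$ for the number of neighbors of $x$ in a set $A$.

Consider a configuration $\sigma:\Lambda\to\Z$, where grains that leave $\Lambda$ are lost. By the \emph{least action principle}~\cite{FLP}, its odometer is the pointwise smallest function $u:\Z^d\to\{0,1,2,\ldots\}$ such that
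\begin{equation}\label{eq:stable}
\sigma+\Delta^1u\leq 2d-1\quad\text{on }\Lambda.
\end{equation}
It vanishes outside $\Lambda$, and the final configuration is $\sigma+\Delta^1u$.

A configuration $s\leq2d-1$ is \emph{recurrent} if every nonempty $A\subset\Lambda$ contains a site with $s(x)\geq\deg_A(x)$. For each $\sigma$ there is exactly one $u:\Z^d\to\Z$ that vanishes outside $\Lambda$ and makes $\sigma+\Delta^1u$ recurrent~\cite{Dhar,HLMPPW}. We call it the \emph{recurrent potential} of $\sigma$. When $\sigma=0$, the resulting configuration is the identity of the sandpile group.

\subsection{The sandpile as a monotone scheme}

\begin{definition}[Sub- and supersolutions]\label{def:sub}
A function $u:\Lambda\cup\partial\Lambda\to\Z$ is a \emph{supersolution} for $\sigma$ on $\Lambda$ if it satisfies~\eqref{eq:stable}. It is a \emph{subsolution} for $\sigma$ on $\Lambda$ if every nonempty $A\subset\Lambda$ contains a site $x$ with
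\[ \sigma(x)+\Delta^1u(x)\geq\deg_A(x). \]
\end{definition}

Both properties pass to subsets of $\Lambda$, and both survive the addition of an affine function with integer coefficients. The recurrent potential has both properties on $\Lambda$.

The odometer $u$ is a supersolution on $\Lambda$ and a subsolution on $\{u>0\}$. To see the latter, let $A\subset\{u>0\}$ be nonempty. By minimality, $u-1_A$ violates~\eqref{eq:stable} at some site $x$. This site lies in $A$, since elsewhere the Laplacian has not increased. Hence $\sigma(x)+\Delta^1u(x)+2d-\deg_A(x)\geq2d$.

We need the familiar comparison principle in a form that allows two different configurations.

\begin{theorem}[Discrete comparison principle]\label{thm:comparison}
Let $u$ be a subsolution for $\sigma$ and $v$ a supersolution for $\sigma'$ on $\Lambda$. Suppose that $z=u-v$ satisfies $\max_\Lambda z>\max_{\partial\Lambda}z$. Then $z$ attains its maximum at a site $x\in\Lambda$ where
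\[ \sigma(x)>\sigma'(x)\quad\text{and}\quad-\Delta^1z(x)\leq2d-1+\sigma(x)-\sigma'(x). \]
\end{theorem}
\begin{proof}
Let $A\subset\Lambda$ be the set of maximizers, and let $x\in A$ be given by Definition~\ref{def:sub}. Because $z$ takes integer values,
\[ \deg_A(x)-2d\geq\Delta^1z(x)\geq\deg_A(x)-\sigma(x)-(2d-1)+\sigma'(x). \]
Both claims follow.
\end{proof}

\subsection{Classical estimates}
We use the following known results.

\begin{enumerate}
\item[(E1)] Let $G$ be the fundamental solution of $-\Delta$ on $\R^d$. There is a function $G^1$ on $\Z^d$ with $-\Delta^1G^1=1_{\{0\}}$ and $G^1(x)=G(x)+\bO(|x|^{-d})$ for $x\neq0$~\cite[Theorems~4.3.1 and~4.4.4]{LL}. Put $G^h(x)=h^{2-d}G^1(x/h)$ if $d\geq3$, and $G^h(x)=G^1(x/h)-\frac1{2\pi}\log h$ if $d=2$. Then $-\Delta^hG^h=h^{-d}1_{\{0\}}$ and
\[ |G^h(x)-G(x)|\leq Ch^2|x|^{-d},\qquad|\nabla_i\nabla_jG^h(x)|\leq C(h+|x|)^{-d}. \]
\item[(E2)] If $\Delta^hf=0$ in $B_t(x)$ and $t/h$ is large, then the difference quotients of $f$ of order $n\leq3$ are bounded in $B_{t/2}(x)$ by $Ct^{-n}\max_{B_{t+h}(x)}|f|$. This follows by iterating~\cite[Theorem~6.3.8]{LL}.
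\item[(E3)] Let $B\subset\R^n$ be a ball and let $f\in C^\infty(\bar B)$ be positive. The problem $\det D^2\Psi=f$ in $B$, $\Psi=0$ on $\partial B$, has a convex solution in $C^\infty(\bar B)$~\cite{CNS}. By Aleksandrov's estimate~\cite[Theorem~1.4.2]{Gutierrez}, $|\Psi|\leq C\diam(B)(\int_Bf)^{1/n}$.
\item[(E4)] If $f$ is convex on $B_t(x)$, then $|f|+t|Df|\leq C\avg_{B_t(x)}|f|$ almost everywhere in $B_{t/2}(x)$~\cite[Section~6.3]{EG}.
\item[(E5)] Let $F$ be a function of $n$ independent random variables that changes by at most one when a single variable is altered. Then each of the events $\{F-\Eb F\geq t\}$ and $\{F-\Eb F\leq-t\}$ has probability at most $\exp(-2t^2/n)$~\cite{McDiarmid}.
\end{enumerate}

\section{Sensitivity of the Odometer to the Data}\label{sec:sensitivity}

Without the integer constraint, \eqref{eq:stable} would be a standard discretization of an obstacle problem for the Laplacian. This section shows that the constraint makes the odometer far more sensitive to a single grain. It also shows that the combined effect of many grains can still be controlled.

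\subsection{The effect of one grain}
Let $\Lambda=\{|x|_\infty<n\}$. The constant configuration $2d-1$ has odometer zero. We claim that after one grain is added at the origin, the odometer is $u(x)=(n-|x|_\infty)_+$.

For $x\neq0$, let $j(x)$ be the number of coordinates with $|x_i|=|x|_\infty$. Then $\sigma+\Delta^1u$ equals $0$ at the origin, $2d-1$ where $j=1$, and $2d-1-j$ where $j\geq2$. So $u$ is a supersolution. Given a nonempty set $A\neq\{0\}$, choose $x\in A$ with $|x|_\infty$ maximal and, subject to this, with $j(x)$ minimal. Then $\deg_A(x)\leq2d-1$ if $j=1$, and $\deg_A(x)\leq2d-2j$ if $j\geq2$. So $u$ is also a subsolution, and the claim follows from least action and Theorem~\ref{thm:comparison}.

One grain can therefore move the odometer by $n$, against $\bO(\log n)$ in the linear problem. For random data, a direct application of (E5) would bound the fluctuations only by $n^{1+d/2}$. This is useless, because the odometer itself is $\bO(n^2)$.

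\subsection{The effect of many grains}
Fortunately these effects do not add up. Let $Q_L=\{x\in\Z^d:|x|<L\}$. The next lemma is an integer version of the discrete Aleksandrov argument of Kuo and Trudinger~\cite{KT}. Bou-Rabee~\cite{BouRabee} bounds sets of supergradients in a similar way. See also~\cite{KLSS}, where many added grains are linked to the Monge--Amp\`ere equation.

\begin{lemma}[Counting estimate]\label{lem:count}
Let $|\sigma|,|\sigma'|\leq K$, $L\geq1$ and $\delta L\geq\sqrt d$. Let $u$ be a subsolution for $\sigma$ and $v$ a supersolution for $\sigma'$ on $Q_L$. Suppose that for some $p\in\R^d$, the difference $z=u-v$ satisfies
\[ z(x)-z(0)-p\cdot x\leq-2\delta L^2,\quad x\in\partial Q_L. \]
Then $\sigma$ and $\sigma'$ differ on at least $c(\delta L)^d$ sites of $Q_L$, where $c=c(d,K)>0$.
\end{lemma}
\begin{proof}
There are at least $c(\delta L)^d$ vectors $q\in\Z^d$ with $|q-p|<\delta L$. Since $|x|\leq2L$ on $\partial Q_L$, each of them satisfies $z(x)-q\cdot x<z(0)$ there. By Theorem~\ref{thm:comparison}, the function $z(x)-q\cdot x$ has a maximizer $x_q\in Q_L$ with $\sigma(x_q)>\sigma'(x_q)$ and $-\Delta^1z(x_q)\leq2d-1+2K$.

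If $x_q=x$, then
\[ z(x+e_i)-z(x)\leq q_i\leq z(x)-z(x-e_i),\quad i=1,\ldots,d. \]
The lengths of these $d$ intervals sum to $-\Delta^1z(x)$. Hence a given site equals $x_q$ for at most $(2d+2K)^d$ values of $q$.
\end{proof}

\subsection{Random data}
Let $\eta(x)$, $x\in\Z^d$, be i.i.d.\ integers with $|\eta|\leq K$. Fix $L$ and $\delta$ as in Lemma~\ref{lem:count}. For a symmetric matrix $X$, we define two sets of configurations $\sigma:Q_L\to\Z\cap[-K,K]$.
\begin{itemize}
\item $\sigma\in E^+(X)$ if there are a subsolution $u$ for $\sigma$ on $Q_L$ and $p\in\R^d$ such that $u-u(0)\leq P_{p,X}-\delta L^2$ on $\partial Q_L$.
\item $\sigma\in E^-(X)$ if there are a supersolution $v$ for $\sigma$ on $Q_L$ and $q\in\R^d$ such that $v-v(0)\geq P_{q,X}+\delta L^2$ on $\partial Q_L$.
\end{itemize}
The following alternative will play the role that consistency plays for an ordinary scheme.

\begin{lemma}[Alternative for quadratics]\label{lem:alternative}
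For every symmetric matrix $X$,
\[ \min\big\{\Pb(\eta\in E^+(X)),\,\Pb(\eta\in E^-(X))\big\}\leq\exp\big(-c(\delta^2L)^d\big). \]
\end{lemma}
\begin{proof}
We may assume that $E^+(X)$ is nonempty. Let $F(\eta)$ be the least number of sites of $Q_L$ at which $\eta$ must be changed in order to enter $E^+(X)$. Then $F=0$ on $E^+(X)$. By Lemma~\ref{lem:count}, $F\geq t:=c(\delta L)^d$ on $E^-(X)$. So either $F-\Eb F\leq-t/2$ on the first set, or $F-\Eb F\geq t/2$ on the second. Now apply (E5) with $n\leq CL^d$.
\end{proof}

\section{Convergence Rate Bounds}\label{sec:convergence}

We now turn to the error bound, which is stated in Theorem~\ref{thm:main}.

\subsection{Hypotheses on Geometry and Data}

\begin{hypothesis}[Conditions on domain and data]\label{hyp:main}
We assume the following.
\begin{enumerate}
\item The set $\Omega\subset\R^d$ is open and bounded, contains the origin, and satisfies a uniform exterior ball condition.
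\item The set $W$ is empty, all of $\R^d$, or a bounded Lipschitz domain.
\item The background $\eta(x)$, $x\in\Z^d$, consists of i.i.d.\ integers with $|\eta|\leq K$. Constant backgrounds are allowed.
\item The mass of the point source is a number $m\geq0$.
\end{enumerate}
\end{hypothesis}

Unless stated otherwise, constants depend only on $d,\Omega,W,K,m$ and the exponents chosen below.

\subsection{Approximation Scheme}
On the grid $\G^h=\Omega\cap h\Z^d$, we consider the initial configuration
\[ \sigma^h(x)=\eta(x/h)1_W(x)+\lfloor mh^{-d}\rfloor1_{\{0\}}(x). \]
We let $u^h(x)$ be $h^2$ times the value at $x/h$ of the odometer of $\sigma^h(h\,\cdot)$ on $h^{-1}\G^h$. Alternatively, we may use the recurrent potential for every $h$; all results of this section hold for both choices. Thus $u^h$ vanishes outside $\G^h$, and the final sandpile is $s^h=\sigma^h+\Delta^hu^h$.

As in~\cite{PS13}, we remove the singularity by setting
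\[ w^h=u^h-m_hG^h,\qquad m_h=h^d\lfloor mh^{-d}\rfloor. \]
Then
\begin{equation}\label{eq:wh}
\Delta^hw^h=s^h-\eta(\cdot/h)1_W\quad\text{on }\G^h.
\end{equation}

\begin{lemma}[Solution bounds]\label{lem:bounds}
For all sufficiently small $h$ and every background, $|w^h|+|\Delta^hw^h|\leq C$ on $\G^h$. In a fixed neighborhood of $\partial\Omega$, we also have $|u^h(x)|\leq C(\dist(x,\partial\Omega)+h)$.
\end{lemma}
\begin{proof}
Where the subsolution property holds, taking $A=\{x\}$ gives $s^h(x)\geq0$. Where the odometer vanishes, $s^h\geq\sigma^h\geq-K$. Since $s^h\leq2d-1$, the right-hand side of~\eqref{eq:wh} is bounded.

Let $\chi\in C_c^\infty(\Omega)$ equal one near the origin, and put
\[ f=u^h-m_h\chi G^h=w^h+m_h(1-\chi)G^h. \]
This function vanishes outside $\G^h$, and $|\Delta^hf|\leq C$ on $\G^h$ by (E1). Let $B_a(y)$ be an exterior ball at a boundary point, and let $\psi(x)=a^{-d}-|x-y|^{-d}$. For small $h$ we have $\Delta^h\psi\leq-c$ on $\G^h$, and $\psi\geq-Ch$ at the neighbors of $\G^h$. The maximum principle for $\Delta^h$ gives $|f|\leq C(\psi+Ch)$. Using the boundary point nearest to $x$, we find $|f(x)|\leq C(\dist(x,\partial\Omega)+h)$. This implies the remaining bounds.
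\end{proof}

\subsection{Convergence Rates}

\begin{theorem}[Convergence rate bounds]\label{thm:main}
Assume Hypothesis~\ref{hyp:main}. There is a deterministic function $w\in C(\bar\Omega)$ with the following property. For each $0<\alpha<1/(3d+5)$, there are constants $C,\beta>0$ and a random variable $h_*$ such that
\begin{equation}\label{eq:tail}
\Pb(h_*<t)\leq C\exp(-t^{-\beta}),\quad t>0,
\end{equation}
and
\begin{equation}\label{eq:rate}
\|w^h-w\|_{L^\infty(\G^h)}\leq Ch^\alpha,\quad0<h\leq h_*.
\end{equation}
If the background is constant, then $h_*$ is a positive constant.
\end{theorem}

\begin{remark}
Let $u=w+mG$. By (E1), the bound~\eqref{eq:rate} gives
\begin{equation}\label{eq:rateu}
|u^h(x)-u(x)|\leq C\big(h^\alpha+h^2|x|^{-d}\big),\quad x\in\G^h\setminus\{0\}.
\end{equation}
When $m=0$, we simply have $u^h=w^h$ and $u=w$.
\end{remark}

Following the outline of~\cite{PS13}, we compare two solutions near a point where their difference is strictly concave. In our case these are solutions on two lattices of comparable spacing. A first barrier keeps the point away from the source and from $\partial W$. A second barrier produces a quadratic that separates the two solutions on balls much larger than the lattice spacing. Lemma~\ref{lem:alternative} shows that such a quadratic is very unlikely to exist.

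\subsubsection{Construction of barrier functions}
Both barriers come from the following convex counterpart of the construction in~\cite{HT}.

\begin{lemma}[Barrier for a cap]\label{lem:barrier}
Let $N\subset\bar B_{R_0}\subset\R^n$ be a compact set of volume at most $\mu$, where $\mu>0$. There is a convex, $1$-Lipschitz function $\Phi:\R^n\to\R$ with $\Phi(0)=0$ such that:
\begin{enumerate}
\item $\Phi$ is smooth on $\bar B_{2R_0}$, with positive definite Hessian;
\item $\Phi$ is the maximum of its tangent planes at the points of $\bar B_{2R_0}$;
\item $\det D^2\Phi\geq c/\mu$ on $N$, where $c=c(n,R_0)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a smooth positive $f$ on $\bar B_{3R_0}$ with $f\geq1/\mu$ on $N$ and $\int f\leq2$. The solution $\Psi$ given by (E3) is bounded by a constant. By convexity, $|D\Psi|\leq C$ on $\bar B_{2R_0}$. Let $\Phi$ be the maximum of the tangent planes of $(\Psi-\Psi(0))/C$ at the points of $\bar B_{2R_0}$.
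\end{proof}

\subsubsection{A barrier along the graph of the gradient}
In Lemmas~\ref{lem:flat} and~\ref{lem:separation}, constants depend only on $d$. Given $0<r\leq1$, we measure convexity at scale $r$ by
\[ \Dt f(x)=\frac{\avg_{B_{8r}(x)}f-f(x)}{(8r)^2}. \]
Where $\Dt f$ is bounded, the graph of $\partial_if$ lies in a cap of volume $\bO(r)$ in $\R^{d+1}$. The barrier for this cap can stay close to an affine function only on thin sets. So if it is nearly affine along a piece of the graph, that piece is nearly planar.

\begin{lemma}[Approximation by quadratics]\label{lem:flat}
Let $f:\R^d\to\R$ be convex and $3$-Lipschitz, and let $E=\{x\in\bar B_1:\Dt f(x)\leq1\}$. There is a compact family $\Lf$ of affine functions on $\R^d\times\R^d$,
\[ \ell(y,p)=q\cdot y+z\cdot p+a,\qquad|q|,|z|,|a|\leq C_1, \]
such that $\Phi=\max_{\ell\in\Lf}\ell$ has the following property. For all $x\in E$ and $\ell\in\Lf$, there are $p\in\R^d$ and a symmetric $X$ with $|X|\leq C_1$ such that
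\begin{equation}\label{eq:flat}
\max_{|\xi|\leq r}|f(x+\xi)-f(x)-P_{p,X}(\xi)|\leq Cr^{1/(d+1)}\tau,
\end{equation}
where $\tau=\avg_{y\in B_{2r}(x)}(\Phi-\ell)(y,Df(y))$.
\end{lemma}
\begin{proof}
{\bf Step 1}: We construct the barrier. Let $x\in E$ and let $p^0$ be a subgradient of $f$ at $x$. The convex function $f-f(x)-p^0\cdot(\cdot-x)$ is nonnegative, and its average over $B_{8r}(x)$ is at most $64r^2$. By (E4),
\begin{equation}\label{eq:gradosc}
|Df-p^0|\leq C'r
\end{equation}
at all points of differentiability in $\bar B_{2r}(x)$. For $i=1,\ldots,d$, let $N_i\subset\R^{d+1}$ be the union, over all such $x$ and $p^0$, of the cylinders
\begin{equation}\label{eq:cylinder}
\bar B_{2r}(x)\times[p^0_i-C'r,\,p^0_i+C'r].
\end{equation}
This set is compact and lies in a ball $\bar B_{R_0}$ with $R_0=R_0(d)$. For almost every $y$, its fiber over $y$ lies within $2C'r$ of $\partial_if(y)$. Hence $|N_i|\leq Cr$.

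Let $\Phi_i$ be the barrier of Lemma~\ref{lem:barrier}, so that $\det D^2\Phi_i\geq c/r$ on $N_i$. Let $\Lf$ consist of the sums $\ell(y,p)=\sum_i\ell_i(y,p_i)$, where $\ell_i$ is a tangent plane of $\Phi_i$ at a point of $\bar B_{2R_0}$. Then $\Phi(y,p)=\sum_i\Phi_i(y,p_i)$.

{\bf Step 2}: We show that $Df$ is nearly affine. Fix $x\in E$ and $\ell\in\Lf$. In this step all averages are over $B_{2r}(x)$. Let $p+A(y-x)$ be the $L^2$ projection of $Df$ onto affine maps on this ball, and put
\[ \omega(y)=Df(y)-p-A(y-x),\qquad\kappa=r^{-1}\avg|\omega|. \]
By~\eqref{eq:gradosc}, $|A|\leq C$ and $\kappa\leq C$.

Fix $i$, and write $Y(y)=(y,\partial_if(y))$ and $H=\Phi_i-\ell_i\geq0$. The functions
\[ \psi_j(y)=\frac{y_j-x_j}{2r}\quad(1\leq j\leq d),\qquad\psi_{d+1}=\tfrac12(\sgn\omega_i-\avg\sgn\omega_i) \]
have mean zero and are bounded by one. Set $Y_0=\avg Y$ and $b_j=\avg(\psi_jY)$. Each point $Y_0\pm b_j$ is an average of $Y$ with weight $1\pm\psi_j\in[0,2]$. It therefore lies in the cylinder~\eqref{eq:cylinder}, and Jensen's inequality gives $H(Y_0\pm b_j)\leq2\tau$. Thus the convex hull of these points lies in $N_i$, and $0\leq H\leq2\tau$ on it.

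Let $J=|\det(b_1,\ldots,b_{d+1})|$. The shear $(y,t)\mapsto(y,t-(Ay)_i)$ maps $b_j$ to $(\avg(\psi_jy),\avg(\psi_j\omega_i))$. Since $\omega_i$ is orthogonal to affine functions, this vector is $(\frac{2r}{d+2}e_j,0)$ for $j\leq d$. For $j=d+1$, its last entry is $\frac12\avg|\omega_i|$. Hence
\[ J=cr^d\avg|\omega_i|. \]

Suppose that $J>0$. The polytope $Z=\{Y_0+\sum_jt_jb_j:\sum_j|t_j|\leq\frac12\}$ has volume $J/(d+1)!$. For $Y'\in Z$, the points $Y'\pm b_j/2$ lie in the convex hull above, so convexity gives $|DH(Y')\cdot b_j|\leq4\tau$ for every $j$. Since $DH$ is injective on $Z$,
\[ \frac{cJ}{r}\leq\int_Z\det D^2H=|DH(Z)|\leq\frac{(8\tau)^{d+1}}{J}. \]
So $J^2\leq Cr\tau^{d+1}$, which also holds if $J=0$. Applying this for each $i$ yields
\begin{equation}\label{eq:kappa}
r^2\kappa^{2/(d+1)}\leq Cr^{1/(d+1)}\tau.
\end{equation}

{\bf Step 3}: We pass to a uniform estimate. The convex function $\tilde f(\xi)=r^{-2}(f(x+r\xi)-rp\cdot\xi)$ satisfies $\avg_{B_2}|D\tilde f-A\xi|=\kappa$. Fix $\chi\in C_c^\infty(B_2)$ with integral one. Then
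\[ \int\partial_j\chi\,\partial_i\tilde f=-A_{ij}+\bO(\kappa), \]
and the left-hand side is symmetric in $i,j$. So the symmetric part $X$ of $A$ satisfies $|X-A|\leq C\kappa$.

Let $g$ be $\tilde f-P_{0,X}$ minus its mean over $B_2$. By the Sobolev--Poincar\'e inequality, $\|g\|_{L^{d/(d-1)}(B_2)}\leq C\kappa$. For $|\xi|\leq1$ and $0<t\leq1$, we apply (E4) to the convex function $g+C|\cdot-\xi|^2$ and obtain
\[ |g(\xi)|\leq C\avg_{B_t(\xi)}|g|+Ct^2\leq C\kappa t^{1-d}+Ct^2. \]
The choice $t=c\kappa^{1/(d+1)}$ gives $|g|\leq C\kappa^{2/(d+1)}$ on $\bar B_1$; this is trivial if $\kappa=0$. Scaling back and using~\eqref{eq:kappa} proves~\eqref{eq:flat}.
\end{proof}

\subsubsection{Separation by a quadratic}
At a maximum of $U-V$, the Hessians of $U$ and $V$ are ordered. This fact underlies the comparison theory of viscosity solutions~\cite{CIL}, but a lattice cannot detect it. As in~\cite{CS}, we need quadratics that work on balls of a definite size. We find them by repeatedly taking maxima of translated and tilted copies of $U$, with the barrier of Lemma~\ref{lem:flat} selecting the copies. Envelopes of translated and tilted copies are also used in~\cite{PS13}.

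\begin{lemma}[Separation at a definite scale]\label{lem:separation}
There is a constant $c_0\in(0,1/16]$ with the following property. Let $0<\theta\leq1$ and $r=c_0\theta^{2d+2}$. Let $U,V\in C^2(\bar B_1)$ satisfy $|D^2U|,|D^2V|\leq1$, and suppose that $U-V+\theta|\cdot|^2$ attains its maximum over $\bar B_1$ at the origin. Then there are $x,y\in\bar B_{3/4}$, $p,q\in\R^d$ and a symmetric $X$ with $|X|\leq C$ such that, for $r/2\leq|\xi|\leq r$,
\begin{align*}
U(x+\xi)-U(x)&\leq P_{p,X}(\xi)-\theta r^2/20,\\
V(y+\xi)-V(y)&\geq P_{q,X}(\xi)+\theta r^2/20.
\end{align*}
\end{lemma}
\begin{proof}
We add the same quadratic polynomial to $U$ and $V$ so that $DU(0)=0$, $0\leq D^2U\leq2I$ and $D^2V\leq2I$. We extend $U$ to a convex $2$-Lipschitz function on $\R^d$ by taking the maximum of its tangent planes. Set
\[ \nu=\frac{200C_1r^2}{\theta},\qquad n=\lceil1/\nu\rceil,\qquad t_j=jC_1r^2. \]
If $c_0$ is small, then $t_n\leq\theta/200+C_1r^2\leq\theta/100$.

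{\bf Step 1}: We define convex functions $f_0,\ldots,f_n$. Let $f_0=U$. Given $f_j$, let $\Lf$ and $\Phi$ be provided by Lemma~\ref{lem:flat} for $f=f_j$. For $\ell\in\Lf$ with coefficients $(q,z,a)$, put
\[ f_j^\ell(x)=f_j(x+r^2z)+r^2(q\cdot x+a),\qquad f_{j+1}=\max_{\ell\in\Lf}f_j^\ell. \]
By induction, $f_j$ is convex and $(2+t_j)$-Lipschitz, so the construction can continue. Also by induction, $f_j$ is the maximum of a compact family of functions of the form $U(\cdot+z)+\text{affine}$, with $|z|\leq t_j$. Finally, $|f_{j+1}-f_j|\leq5C_1r^2$ on $\bar B_1$, and therefore
\begin{equation}\label{eq:close}
|f_n-U|\leq\theta/20\quad\text{on }\bar B_1.
\end{equation}

{\bf Step 2}: We define good points. Let $\mathcal S$ be the set of symmetric $X$ with $|X|\leq C_1$ for which there are $x\in\bar B_{3/4}$ and $p\in\R^d$ with
\begin{equation}\label{eq:upper}
U(x+\xi)-U(x)\leq P_{p,X}(\xi)+\theta r^2/100,\quad|\xi|\leq r.
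\end{equation}
Call a point $x$ \emph{good} for a function $f$ if there are $X\in\mathcal S$ and $q\in\R^d$ with
\begin{equation}\label{eq:lower}
f(x+\xi)-f(x)\geq P_{q,X}(\xi)-\theta r^2/100,\quad|\xi|\leq r.
\end{equation}
Goodness commutes with translation and is unaffected by adding an affine function. It also passes from $f$ to any function that is at least $f$ on $\bar B_r(x)$ and equals $f$ at $x$.

Suppose that $|x|\leq3/4-t_j$, and that for $f=f_j$ the left-hand side of~\eqref{eq:flat} is at most $\theta r^2/100$, with $|X|\leq C_1$. Some function $U(\cdot+z)+\text{affine}$ with $|z|\leq t_j$ touches $f_j$ from below at $x$. So~\eqref{eq:upper} holds at $x+z$ with this $X$. Hence $X\in\mathcal S$, and $x$ is good for $f_j$.

{\bf Step 3}: We claim that for $0\leq j\leq n$ and $|x|\leq3/4-t_j$,
\begin{equation}\label{eq:claim}
x\text{ is good for }f_j\quad\text{or}\quad\Dt f_j(x)\geq\min\{1,j\nu\}.
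\end{equation}
For $j=0$ this follows from convexity. Assume it for some $j<n$, and let $|x|\leq3/4-t_{j+1}$. Choose $\ell\in\Lf$, with coefficients $(q,z,a)$, such that $f_{j+1}(x)=f_j^\ell(x)$. For any point $y$, write $y'=y+r^2z$. Then $|x'|\leq3/4-t_j$. Since $f_j^\ell$ touches $f_{j+1}$ from below at $x$, we are done if $x'$ is good for $f_j$ or if $\Dt f_j(x')>1$.

Otherwise Lemma~\ref{lem:flat} applies at $x'$. By Step~2, the left-hand side of~\eqref{eq:flat} must exceed $\theta r^2/100$ there. Consequently
\begin{equation}\label{eq:taularge}
\tau=\avg_{B_{2r}(x')}(\Phi-\ell)(\cdot,Df_j)\geq c\,\theta r^{2-1/(d+1)}=c\,c_0^{-1/(d+1)}\frac{r^2}{\theta}.
\end{equation}
If $f_j$ is differentiable at $y'$, then for every $\tilde\ell\in\Lf$, convexity gives
\[ f_j^{\tilde\ell}(y)-f_j^\ell(y)\geq r^2(\tilde\ell-\ell)(y,Df_j(y')). \]
We maximize over $\tilde\ell$. Since $\Phi-\ell$ is $2C_1$-Lipschitz in its first argument, we obtain
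\[ f_{j+1}(y)-f_j^\ell(y)\geq r^2\big[(\Phi-\ell)(y',Df_j(y'))-2C_1^2r^2\big]. \]
We use this on $B_{2r}(x)$, and we use $f_{j+1}\geq f_j^\ell$ on the rest of $B_{8r}(x)$. This gives
\[ \Dt f_{j+1}(x)\geq\Dt f_j(x')+4^{-d-3}(\tau-2C_1^2r^2). \]
By~\eqref{eq:taularge}, the last term is at least $\nu$ once $c_0$ is small enough. This proves~\eqref{eq:claim}.

{\bf Step 4}: Let $\tilde V=V-\frac\theta2|\cdot|^2$. On $\bar B_1\setminus B_{1/2}$, the hypothesis gives $U-\tilde V\leq(U-\tilde V)(0)-\theta/8$. By~\eqref{eq:close}, the maximum of $f_n-\tilde V$ over $\bar B_1$ is attained at some $y\in B_{1/2}$. Since $B_{8r}(y)\subset B_1$ and $D^2\tilde V\leq2I$,
\[ \Dt f_n(y)\leq\Dt\tilde V(y)\leq\frac d{d+2}<1. \]
By~\eqref{eq:claim}, the point $y$ is good for $f_n$, and hence for $\tilde V$.

So there is a matrix $X$ for which $U$ satisfies~\eqref{eq:upper} at some $x\in\bar B_{3/4}$ and $\tilde V$ satisfies~\eqref{eq:lower} at $y$. Replace $X$ by $X+\frac\theta2I$ and $q$ by $q+\theta y$. The lemma follows, because $\frac\theta4|\xi|^2-\frac{\theta r^2}{100}\geq\frac{\theta r^2}{20}$ when $|\xi|\geq r/2$.
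\end{proof}

\subsubsection{Regularity of the discrete solution}
Fix $\gamma$ with $\alpha<\gamma<1/(3d+5)$. For small $h$, we define
\[ \ep=h^\gamma,\qquad\rho=\ep^{d+1},\qquad M=\log(1/h), \]
and we consider lattice spacings $k\in[3h/4,h]$.

Let $S$ be the centered cubic B-spline. To a function $f$ on $k\Z^d$, we associate the $C^2$ function
\[ \bar f(x)=\sum_{y\in k\Z^d}f(y)\prod_{i=1}^dS\Big(\frac{x_i-y_i}k\Big). \]
This operation reproduces affine functions. The value $\bar f(x)$ is a convex combination of the values $f(y)$ with $|y-x|\leq Ck$. Likewise, $\partial_i\partial_j\bar f(x)$ is a convex combination of the values $\nabla_i\nabla_jf(y)$ at such points. On the lattice, $\bar f$ is obtained from $f$ by averaging with weights $(\frac16,\frac23,\frac16)$ in each coordinate in turn. From (E1), we get
\begin{equation}\label{eq:splineG}
|\bar u^k(x)-\bar w^k(x)-mG(x)|\leq Ch^2|x|^{-d},\quad x\in\bar\Omega,\ |x|\geq\ep.
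\end{equation}

\begin{lemma}[Derivative bounds]\label{lem:deriv}
Let $h$ be small and let $x_0\in\Omega$ satisfy $\dist(x_0,\partial\Omega)\geq\ep$. Suppose that either $f=w^k$, or $f=u^k$ and $|x_0|\geq\ep$. Then on $\bar B_\rho(x_0)$,
\[ |D^2\bar f-D^2\bar f(x_0)|\leq CM,\qquad|\Delta\bar f|\leq CM,\qquad|D^2\bar f|\leq CM\ep^{-d}. \]
Moreover, $|\bar f-f|\leq CMh^2$ at the lattice points of this ball.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bounds} and (E1), we have $|\Delta^kf|\leq C$ and $|f|\leq CM\ep^{2-d}$ in $B_{2\ep/3}(x_0)$. Write $f=f_1+f_2$, where
\[ f_1(x)=-k^d\sum_{y\in k\Z^d\cap B_{\ep/2}(x_0)}G^k(x-y)\Delta^kf(y). \]
Summing the bounds in (E1) gives $|f_1|\leq C$ and $|\nabla_i\nabla_jf_1|\leq CM$ in $B_\ep(x_0)$. The function $f_2$ is discrete harmonic in $B_{\ep/2}(x_0)$. By (E2), its second and third difference quotients in $B_{\ep/4}(x_0)$ are at most $CM\ep^{-d}$ and $CM\ep^{-d-1}=CM/\rho$, respectively.

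Hence on $B_{2\rho}(x_0)$, each $\nabla_i\nabla_jf$ is bounded by $CM\ep^{-d}$ and oscillates by at most $CM$. This proves the first and third estimates. It also gives $\Delta\bar f=\Delta^kf(y)+\bO(M)$ and $\bar f(y)-f(y)=\frac{k^2}6\Delta^kf(y)+\bO(Mk^2)$ for any lattice point $y\in\bar B_\rho(x_0)$. The other two estimates follow.
\end{proof}

\subsubsection{Convergence rates}
We can now compare solutions that have different lattice spacings and different backgrounds. Fix $0<\beta<1-(3d+5)\gamma$.

\begin{lemma}[Comparison of two lattices]\label{lem:twoscale}
For all sufficiently small $h$, there is a set $\Ef_h$ of backgrounds with $\Pb(\eta\notin\Ef_h)\leq\exp(-h^{-\beta})$ and the following property. If $\eta,\eta'\in\Ef_h$ and $k,k'\in[3h/4,h]$, then
\[ \max_{\bar\Omega}\big|\bar w^k[\eta]-\bar w^{k'}[\eta']\big|\leq CM\ep. \]
\end{lemma}
\begin{proof}
{\bf Step 1}: We define $\Ef_h$. Let $C_2$ be the constant in~\eqref{eq:hessians} below, which depends only on the constants in Lemma~\ref{lem:deriv}. Set
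\[ \theta=\frac\ep{C_2M},\qquad R=c_0\theta^{2d+2}\rho,\qquad L=\frac{4R}{5h},\qquad\delta=\frac\ep{25}. \]
For small $h$,
\begin{equation}\label{eq:Llarge}
\ep^2L=cM^{-2d-2}\ep^{3d+5}h^{-1}\geq h^{-\beta}.
\end{equation}
Let $\mathcal X$ be an $(\ep/50)$-net of the symmetric matrices of norm at most $1/h$, with at most $h^{-C}$ elements. For $X\in\mathcal X$, let $E(X)$ be the less likely of the two sets $E^\pm(X)$, defined with the present $L$ and $\delta$; ties are broken arbitrarily.

We let $\eta\in\Ef_h$ if $\eta(j+\cdot)|_{Q_L}\notin E(X)$ for all $X\in\mathcal X$ and all $j\in\Z^d$ with $|j|\leq2\diam(\Omega)/h$. By Lemma~\ref{lem:alternative} and~\eqref{eq:Llarge},
\[ \Pb(\eta\notin\Ef_h)\leq h^{-C}\exp(-ch^{-\beta d})\leq\exp(-h^{-\beta}). \]

Now fix $\eta,\eta',k,k'$ as in the statement. Within this proof, write
\[ u=u^k[\eta],\qquad v=u^{k'}[\eta'],\qquad z=\bar w^k[\eta]-\bar w^{k'}[\eta']. \]
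By symmetry, it suffices to rule out $\max_{\bar\Omega}z>C_3M\ep$ for a large constant $C_3$. Suppose that this inequality holds.

{\bf Step 2}: We move the maximum out of a cap. The set
\[ N=\bar B_{2\ep}\cup\{x:\dist(x,\partial W)\leq\ep^d\} \]
has volume at most $C\ep^d$. Let $\Phi$ be its barrier from Lemma~\ref{lem:barrier}, with $R_0$ fixed so that $\Omega\cup N\subset B_{R_0}$. The inequality of arithmetic and geometric means gives $\Delta\Phi\geq c/\ep$ on $N$. By Lemma~\ref{lem:deriv}, $|\Delta z|\leq CM$ at points of $\Omega$ whose distance from $\partial\Omega$ is at least $\ep$. Hence for a suitable constant $C$, the function
\[ \phi=CM\ep\,\Phi+2\ep|\cdot|^2 \]
satisfies $\Delta(z+\phi)>0$ at all such points of $N$. Moreover, $|\phi|+|D\phi|\leq CM\ep$ on $\bar\Omega$.

Let $x_1$ maximize $z+\phi$ over $\bar\Omega$. If $C_3$ is large, then $z(x_1)\geq2M\ep$. By Lemma~\ref{lem:bounds} and~\eqref{eq:splineG}, $|z|\leq C\ep$ within distance $2\ep$ of $\partial\Omega$. So $\dist(x_1,\partial\Omega)>2\ep$. Since $\Delta(z+\phi)(x_1)\leq0$, it follows that $x_1\notin N$. Let $\ell$ be the tangent plane of $\phi$ at $x_1$. Then $\phi\geq\ell+2\ep|\cdot-x_1|^2$, so $z+\ell+2\ep|\cdot-x_1|^2$ is also maximal at $x_1$.

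On $\bar B_{2\rho}(x_1)$, estimate~\eqref{eq:splineG} gives
\[ |\bar u-\bar v-z|\leq Ch^2\ep^{-d}=o(\ep\rho^2). \]
A maximizer $x_0$ of $\bar u-\bar v+\ell+\ep|\cdot-x_1|^2$ over this ball therefore satisfies $|x_0-x_1|\leq\rho$. Put $B=\bar B_\rho(x_0)$. Then there is an affine function $\ell_0$ with $|D\ell_0|\leq CM\ep$ such that
\begin{equation}\label{eq:max}
\bar u-\bar v+\ell_0+\ep|\cdot-x_0|^2\ \text{ attains its maximum over $B$ at }x_0.
\end{equation}
We also have $(\bar u-\bar v)(x_0)\geq z(x_1)-CM\ep\rho\geq M\ep$. The ball $B$ does not meet $\partial W$, and $x_0$ is at distance at least $\ep$ from $\partial\Omega\cup\{0\}$.

{\bf Step 3}: We separate the solutions. By~\eqref{eq:max}, the matrix $D^2(\bar u-\bar v)(x_0)$ is negative semidefinite. By Lemma~\ref{lem:deriv}, its trace is $\bO(M)$, and hence so is its norm. With $X_0=D^2\bar u(x_0)$, the same lemma now gives
\begin{equation}\label{eq:hessians}
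|D^2\bar u-X_0|\leq C_2M,\qquad|D^2\bar v-X_0|\leq C_2M\quad\text{on }B.
\end{equation}

Since $D(\bar u-\bar v)(x_0)=-D\ell_0$, Taylor's formula gives $\bar u-\bar v\geq M\ep/2$ on $B$. For odometers we have $\bar v\geq0$, so $u\geq M\ep/2-CMh^2>0$ at the lattice points of $B$. For either choice of scheme, then, $u$ is a rescaled subsolution in $B$ and $v$ is a rescaled supersolution.

We apply Lemma~\ref{lem:separation} to
\[ U(\xi)=\frac{(\bar u+\ell_0-P_{0,X_0})(x_0+\rho\xi)}{C_2M\rho^2},\qquad V(\xi)=\frac{(\bar v-P_{0,X_0})(x_0+\rho\xi)}{C_2M\rho^2}. \]
After scaling back, we obtain points $x,y\in\bar B_{3\rho/4}(x_0)$, vectors $p,q$ and a matrix $X$ with $|X-X_0|\leq CM$ such that, for $R/2\leq|\xi|\leq R$,
\begin{equation}\label{eq:separated}
\begin{aligned}
\bar u(x+\xi)-\bar u(x)&\leq P_{p,X}(\xi)-\ep R^2/20,\\
\bar v(y+\xi)-\bar v(y)&\geq P_{q,X}(\xi)+\ep R^2/20.
\end{aligned}
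\end{equation}
Since $|X|\leq CM\ep^{-d}\leq1/h$, there is $\hat X\in\mathcal X$ with $|\hat X-X|\leq\ep/50$.

{\bf Step 4}: We return to the lattice. Let $F(\xi)=\bar u(x+\xi)-\bar u(x)-P_{p,X}(\xi)$. Then $F(0)=0$, $|D^2F|\leq CM$ on $\bar B_R$, and $F\leq0$ on $\partial B_R$. Hence $|DF(0)|\leq CMR$. If $x^*\in k\Z^d$ is nearest to $x$, then $|F(x^*-x)|\leq CMRh$. By~\eqref{eq:Llarge}, both this quantity and the error $|\bar u-u|\leq CMh^2$ are $o(\ep R^2)$.

For $j\in\partial Q_L$, we have $3R/5\leq k|j|\leq4R/5+h$. So~\eqref{eq:separated} applies with $\xi=x^*-x+kj$. For a suitable $\hat p\in\R^d$, the integer-valued function $\hat u(j)=k^{-2}u(x^*+kj)$ therefore satisfies
\[ \hat u(j)-\hat u(0)-P_{\hat p,X}(j)\leq-\frac{\ep R^2}{25k^2}\leq-\frac{\ep L^2}{16},\quad j\in\partial Q_L. \]
Replacing $X$ by $\hat X$ costs at most $\ep L^2/50$. Let $y^*\in k'\Z^d$ be nearest to $y$, and treat $\hat v(j)=(k')^{-2}v(y^*+k'j)$ in the same way. We arrive at
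\begin{equation}\label{eq:latticesep}
\hat u-\hat u(0)\leq P_{\hat p,\hat X}-\delta L^2,\qquad\hat v-\hat v(0)\geq P_{\hat q,\hat X}+\delta L^2\quad\text{on }\partial Q_L.
\end{equation}
All the sites involved lie in $B$, which misses the origin and $\partial W$. There are two cases.

{\bf Case 1}: $B\cap W=\emptyset$. Then $\hat u$ is a subsolution and $\hat v$ is a supersolution for the zero configuration on $Q_L$. So~\eqref{eq:latticesep} contradicts Lemma~\ref{lem:count}.

{\bf Case 2}: $B\subset W$. Then~\eqref{eq:latticesep} says that $\eta(x^*/k+\cdot)|_{Q_L}\in E^+(\hat X)$ and $\eta'(y^*/k'+\cdot)|_{Q_L}\in E^-(\hat X)$. One of these two sets is $E(\hat X)$. This contradicts $\eta,\eta'\in\Ef_h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h_j=(3/4)^j$, and choose $j_0$ so that the preceding lemmas apply for $h\leq h_{j_0}$. For $j\geq j_0$, put $\mathcal F_j=\bigcap_{i\geq j}\Ef_{h_i}$. Let $h_*$ be the largest $h_j$ such that $\eta\in\mathcal F_j$, with $h_*=0$ if there is none. Since
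\[ \Pb(\eta\notin\mathcal F_j)\leq\sum_{i\geq j}\exp(-h_i^{-\beta}), \]
the bound~\eqref{eq:tail} holds after decreasing $\beta$.

Let $\eta\in\mathcal F_j$. By Lemma~\ref{lem:twoscale}, $|\bar w^k-\bar w^{k'}|\leq Ch_i^\alpha$ on $\bar\Omega$ whenever $i\geq j$ and $k,k'\in[h_{i+1},h_i]$. Summing a geometric series shows that $\bar w^h$ converges uniformly to some $w\in C(\bar\Omega)$, with
\[ \max_{\bar\Omega}|\bar w^h-w|\leq Ch^\alpha,\quad h\leq h_j. \]
Any two backgrounds in $\bigcup_j\mathcal F_j$ both belong to $\Ef_{h_i}$ for all large $i$. By Lemma~\ref{lem:twoscale}, they have the same limit. So $w$ is deterministic. As an almost sure limit, it does not depend on $\alpha$.

Finally, $|\bar w^h-w^h|\leq Ch^\gamma$ on $\G^h$. This follows from Lemma~\ref{lem:deriv} at distance at least $h^\gamma$ from $\partial\Omega$. At the remaining points, it follows from Lemma~\ref{lem:bounds}, (E1) and~\eqref{eq:splineG}. This proves~\eqref{eq:rate}.
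\end{proof}

\section{Approximation of the Limiting Density}\label{sec:density}

The sandpile $s^h$ is a second difference of the odometer, and it oscillates from site to site. We recover its limit as Hamfeldt and Turnquist recover gradients~\cite{HT}, with a stencil wide enough to absorb the known error in the solution.

By Lemma~\ref{lem:bounds} and Theorem~\ref{thm:main}, the distribution $\Delta w$ belongs to $L^\infty(\Omega)$. We define the limiting density by
\[ s=\Delta w+\Eb[\eta(0)]1_W. \]
Fix $\psi\in C_c^\infty(B_1)$ with integral one, and let $\psi_r=r^{-d}\psi(\cdot/r)$. For a grid function $f$, set
\[ \Af_rf(x)=h^d\sum_{y\in\G^h}\psi_r(x-y)f(y). \]
Constants may now depend on $\psi$.

\begin{theorem}[Error bounds for the density]\label{thm:density}
In Theorem~\ref{thm:main}, the variable $h_*$ can be chosen so that the following also holds. If $h\leq h_*$, $h^{\alpha/2}\leq r\leq1$ and $B_{2r}(x)\subset\Omega$, then
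\[ |\Af_rs^h(x)-(\psi_r*s)(x)|\leq C\frac{h^\alpha}{r^2}. \]
\end{theorem}

In particular, if $r\to0$ and $h^\alpha/r^2\to0$, then almost surely $\Af_rs^h\to s$ at every Lebesgue point of $s$.

\begin{proof}
By~\eqref{eq:wh}, $s^h$ is the sum of $\Delta^hw^h$ and $\eta(\cdot/h)1_W$. Summation by parts gives
\[ \Af_r\Delta^hw^h(x)=h^d\sum_y(\Delta^h\psi_r)(x-y)\,w^h(y). \]
Replacing $w^h$ by $w$ changes this by at most $Ch^\alpha/r^2$. Since $w$ and $\Delta w$ are bounded, $|Dw|\leq C/r$ in $B_{3r/2}(x)$. The resulting sum therefore differs from $(\psi_r*\Delta w)(x)$ by at most $Ch/r^3\leq Ch^\alpha/r^2$.

For the second term, partition $\Z^d$ into cubes of side $\lceil h^{-1/2}\rceil$. We add one requirement to the definition of $\Ef_h$: on every cube that meets $B_{2\diam(\Omega)/h}$, the average of $\eta$ is within $h^{1/4}$ of $\Eb[\eta(0)]$. By (E5), this fails with probability at most $Ch^{-d}\exp(-ch^{-1/2})$. So~\eqref{eq:tail} remains valid with a smaller $\beta$.

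For $h\leq h_*$, we use the partition belonging to the $h_j$ with $h_{j+1}<h\leq h_j$. Freezing $\psi_r$ on each rescaled cube costs $Ch^{1/2}/r$. So does discarding the cubes that meet the Lipschitz boundary $\partial W$. Hence
\[ \big|\Af_r(\eta(\cdot/h)1_W)(x)-\Eb[\eta(0)](\psi_r*1_W)(x)\big|\leq C\Big(h^{1/4}+\frac{h^{1/2}}r\Big)\leq C\frac{h^\alpha}{r^2}.\qedhere \]
\end{proof}

\section{Examples}\label{sec:examples}

We finish by applying these bounds to three standard problems. Throughout, $0<\alpha<1/(3d+5)$.

\subsection{The single-source sandpile}
Add $n$ grains at the origin of $\Z^d$ to a bounded i.i.d.\ background with $\eta\leq2d-2$, and let $u_n$ be the odometer. The case $\eta=0$ is the problem of~\cite{PS13}. By~\cite{FLP} and monotonicity in the initial configuration, all topplings take place within distance $Cn^{1/d}$ of the origin. We may therefore take $h=n^{-1/d}$, $m=1$, $W=\R^d$, and let $\Omega$ be a ball so large that the topplings stay far from its boundary. As before, $u=w+G$, with $u(0)=+\infty$.

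\begin{corollary}[Rates for a single source]\label{cor:single}
If $n^{-1/d}\leq h_*$, then
\[ |u_n(x)-n^{2/d}u(n^{-1/d}x)|\leq Cn^{(2-\alpha)/d}+Cn|x|^{-d},\quad x\in\Z^d\cap n^{1/d}\Omega,\ x\neq0. \]
If in addition $\eta\leq d-1$ and $n\geq C$, then the Hausdorff distance between $n^{-1/d}\{u_n>0\}$ and $\{u>0\}$ is at most $Cn^{-\alpha/(2d)}$.
\end{corollary}
\begin{proof}
The first bound is~\eqref{eq:rateu}. For the second, note that $w$ is bounded and $G$ blows up at the origin. So there is a constant $r_0>0$ such that $u>0$ in $B_{2r_0}$, and $u^h>0$ at lattice points with $h^{\alpha/2}\leq|x|\leq2r_0$. It remains to consider points outside $B_{2r_0}$.

We use the usual nondegeneracy argument for obstacle problems. Let $u^h(x)>0$, $|x|\geq r_0$ and $2\sqrt d\,h\leq t\leq r_0/4$. Put $\hat u(j)=h^{-2}u^h(x+hj)$ and $\Lambda=\{j\in Q_{t/h}:\hat u(j)>0\}$. The function $v(j)=\frac12\sum_ij_i(j_i+1)$ is nonnegative and integer-valued, with $\Delta^1v=d$. It is thus a supersolution on $\Lambda$. Since $\hat u(0)>v(0)$, Theorem~\ref{thm:comparison} gives $j\in\partial\Lambda$ with $\hat u(j)>v(j)\geq0$. This site must lie in $\partial Q_{t/h}$, where $v(j)\geq|j|^2/4$. Hence
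\begin{equation}\label{eq:nondeg}
\max_{\bar B_{t+h}(x)}u^h\geq t^2/4.
\end{equation}
Letting $h\to0$ shows that $\max_{\bar B_t(x)}u\geq t^2/4$ whenever $u(x)>0$, $|x|\geq2r_0$ and $0<t\leq r_0/4$.

In the region concerned, $u$ is Lipschitz and $|u^h-u|\leq Ch^\alpha$. Take $t$ to be a large multiple of $h^{\alpha/2}$. Then~\eqref{eq:nondeg} and its limiting form show that each positivity set lies within distance $2t$ of the other.
\end{proof}

\subsection{The random sandpile}
Let $W$ be a bounded Lipschitz domain. Place $\eta$ on $\Z^d\cap nW$, put no grains elsewhere, and stabilize on all of $\Z^d$. This is the problem of~\cite{BouRabee} with i.i.d.\ data.

All topplings occur within distance $Cn$ of the origin. To see this, apply least action to a nonnegative integer function of one coordinate, supported in $[-Cn,Cn]$, whose second difference is at most $-K$ on the projection of $nW$ and at most one elsewhere. So Theorems~\ref{thm:main} and~\ref{thm:density} apply with $h=1/n$, $m=0$ and $\Omega$ a large ball. In particular, with probability at least $1-C\exp(-n^\beta)$, the odometer satisfies
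\[ |u_n(x)-n^2u(x/n)|\leq Cn^{2-\alpha},\quad x\in\Z^d\cap n\Omega. \]

\subsection{The identity element}
Take $m=0$, $W=\emptyset$, and use the recurrent potential. Then $s^h$ is the identity of the sandpile group of $\G^h$. Theorem~\ref{thm:density} bounds the error in its local averages by $Ch^\alpha/r^2$. This holds in every dimension and on every domain allowed by Hypothesis~\ref{hyp:main}, including convex domains and domains with $C^2$ boundary.

Taking instead $W=\R^2$ and $\eta=1$ gives the planar boundary value problem of~\cite{PS20}. Theorem~\ref{thm:main} provides a rate for that problem without the regularity assumption on the limit.

\section{Conclusion}\label{sec:conclusion}

We have shown that the scaling limit of the Abelian sandpile is attained at an algebraic rate, with an explicit exponent that depends only on the dimension. The proof uses little about the sandpile beyond its comparison principle, its invariance under integer translations and tilts, and the bound on the Laplacian of its odometer.

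Barriers concentrated on small caps served two purposes. One kept the comparison away from the singularities of the data. The other supplied separating quadratics at a scale that the lattice can resolve. The counting estimate then let us treat random and constant backgrounds together, with constants that depend on the law of the background only through its bound $K$.

We do not claim that the exponent $1/(3d+5)$ is sharp, and finding the optimal rate remains open. Our estimates control local averages of the sandpile but do not identify its microscopic patterns. It would be interesting to combine them with the pattern stability theory of~\cite{PS20}, and to extend them to unbounded or correlated backgrounds.

\end{document}
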